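\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Effbar}{\overline{\operatorname{Eff}}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\M}[2]{\mathcal{M}_{#1,#2}}
\newcommand{\Mbar}[2]{\overline{\mathcal{M}}_{#1,#2}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Extremal divisors of general type]{Pentagon foldings and extremal divisors of general type on moduli of pointed rational curves}
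\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for every $n\geq 8$ the pseudo-effective cone of $\overline{\mathcal{M}}_{0,n}$ has extremal rays spanned by rigid prime divisors of infinitely many stable birational types. Hence the cone is not polyhedral even up to pseudo-automorphisms. For $n=8$ the divisors are of general type and have unbounded volume. They are components of reducible fibres of an isoresidual fibration that has been twisted by foldings of pentagons.
\end{abstract}

\maketitle

\section{Introduction}

A differential on $\PP^1$ is determined up to scale by its zeros and poles. Its residues therefore give a map from $\M{0}{n}$ to a projective space, and different ways of declaring the marked points to be zeros or poles give different fibrations of the same moduli space. This paper combines two such fibrations of $\M{0}{8}$. The fibres of the first are curves of genus four. The fibres of the second are spaces of pentagons, which have an infinite group of symmetries. Together they produce extremal divisors of infinitely many birational types. We work over $\CC$.

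The pseudo-effective cone $\Effbar(\Mbar{0}{n})$ is polyhedral for $n\leq 6$. For $n=6$, Hassett and Tschinkel~\cite{HT} proved that it is spanned by the boundary and the Keel--Vermeire divisors. Further extremal divisors for larger $n$ were constructed by Castravet and Tevelev~\cite{CT13}, Opie~\cite{Opie}, Doran, Giansiracusa and Jensen~\cite{DGJ}, and Dutour Sikiri\'c and Jovinelly~\cite{DSJ}. Answering a question of Hu and Keel~\cite{HK}, Castravet and Tevelev~\cite{CT15} showed that $\Mbar{0}{n}$ is not a Mori Dream Space for $n\geq134$, a bound reduced to $13$ in~\cite{GK} and to $10$ in~\cite{HKL}.

Castravet, Laface, Tevelev and Ugaglia~\cite{CLTU} then proved that the cone is not polyhedral for $n\geq10$. Mullane~\cite{Mullane} reached $n\geq 8$ by studying the moving curve given by the fibre of a residue map. Most recently, Braun~\cite{Braun} settled the case $n=7$. He relates a triple cover of $\Mbar{0}{7}$ to the Hilbert square of a K3 surface $S$ and obtains an infinite sequence of rigid extremal divisors, each dominated by $\PP^1\times S$.

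These results leave room for a weaker kind of finiteness. A K3 surface may contain infinitely many negative curves, but they form finitely many orbits under its automorphism group, and the cone conjecture predicts similar behaviour for Calabi--Yau pairs~\cite{Totaro}. One may therefore ask whether $\Effbar(\Mbar{0}{n})$ is generated by finitely many divisors up to symmetry, or at least by divisors of finitely many birational types. We show that both fail in the whole range of Mullane's theorem.

Call a prime divisor $D$ on a smooth projective variety $X$ \emph{negative} if there is a class $\alpha\in N_1(X)$ with
\begin{equation}\label{eq:neg}
\alpha\cdot D<0\qquad\text{and}\qquad \alpha\cdot G\geq0\ \text{ for every prime divisor }G\neq D.
\end{equation}
Such a divisor is rigid and spans an extremal ray of $\Effbar(X)$, see Lemma~\ref{lem:neg}. We write $\vol(D)$ for the volume of the canonical class of a smooth projective model of $D$. It is a birational invariant, and is positive exactly when $D$ is of general type.

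\begin{theorem}\label{thm:gentype}
For every $c>0$ there is a negative prime divisor $D\subset\Mbar{0}{8}$ of general type with $\vol(D)>c$.
\end{theorem}

Pulling back under the forgetful morphisms gives our main theorem.

\begin{theorem}\label{thm:main}
For every $n\geq8$, the cone $\Effbar(\Mbar{0}{n})$ has infinitely many extremal rays spanned by rigid prime divisors, no two of which are stably birational. Any set of prime divisors whose classes span a dense subcone of $\Effbar(\Mbar{0}{n})$ contains all of these divisors.
\end{theorem}

A \emph{pseudo-automorphism} is a birational self-map that is an isomorphism in codimension one. The following consequence requires no knowledge of the group of such maps.

\begin{corollary}\label{cor:orbits}
Let $n\geq 8$. There is no polyhedral cone in $\Effbar(\Mbar{0}{n})$ whose translates under pseudo-automorphisms span a dense subcone. Further, the divisors of any set of homogeneous generators of the Cox ring of $\Mbar{0}{n}$ lie in infinitely many orbits of the pseudo-automorphism group.
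\end{corollary}

Eight is the least number of points for which Theorem~\ref{thm:gentype} can hold, by a standard application of the minimal model program.

\begin{proposition}\label{prop:seven}
For $5\leq n\leq7$, every negative prime divisor on $\Mbar{0}{n}$ is uniruled.
\end{proposition}

For $n\geq9$ the divisors of Theorem~\ref{thm:main} are birational to products of $\PP^{n-8}$ with fourfolds of general type. We do not determine whether $\Mbar{0}{n}$ has negative divisors that are themselves of general type for every $n\geq 9$.

The construction starts from the residue map $f:\Mbar{0}{8}\dashrightarrow\PP^4$ of signature $(1,3,-1^6)$, one of the fibrations with projective general fibre found in~\cite{Mullane}. We compose it with a birational automorphism $\gamma$ that preserves the residues of signature $(1^3,-1^5)$. An invariant pluricanonical form shows that, for $\gamma$ in a suitable subgroup, $f\circ\gamma$ still has projective general fibre. We choose $\gamma$ so that the boundary divisor where the three simple zeros collide is mapped onto a hypersurface $Y\subset\PP^4$. The genus four curves over $Y$ sweep out a second divisor with the same image, and this divisor is negative. By a height estimate we can arrange that $Y$ is not covered by curves of small degree, which forces the divisor to be of general type.

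Several ingredients come from earlier work. Mullane obtains extremal divisors from the reducible fibres of residue maps over the resonance hyperplanes~\cite[\S5.2]{Mullane}. Our automorphisms act on each fibre by the pentagon foldings studied by Cantat and Dujardin~\cite{CD}; the fibres are Hessian quartic surfaces, for whose automorphisms see~\cite{DK}. Braun~\cite{Braun} also uses the orders of a canonical form to follow prime divisors through a birational map.

In \S\ref{sec:res} we describe the two residue maps. In \S\ref{sec:birat} we prove criteria for a divisor in a curve fibration to be negative and to be of general type. In \S\ref{sec:fold} we study the foldings, and in \S\ref{sec:eff} we prove the results stated above.

\section{Residue maps and the strata of differentials}\label{sec:res}

The geometry of residue maps is developed in~\cite{GT,CGPT,CMST}. We need only two signatures, and both can be handled by explicit equations.

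Let $\rho,u\in\CC^k$ with $\sum\rho_i=0$, and put $S_j=S_j(\rho,u)=\sum_i\rho_iu_i^j$. Expanding at infinity gives
\[
\sum_{i=1}^k\frac{\rho_i\,dw}{w-u_i}=\sum_{j\geq1}S_j\frac{dw}{w^{j+1}}.
\]
So this differential vanishes to order at least $a$ at $\infty$ if and only if $S_1=\dots=S_a=0$. This system is invariant under translating $u$ by multiples of $\one=(1,\dots,1)$. We call $\rho$ \emph{non-resonant} if $\sum_{i\in I}\rho_i\ne0$ for every non-empty proper subset $I$ of the indices.

\begin{lemma}\label{lem:vand}
Suppose $\rho$ is non-resonant, $u\notin\CC\one$ and $S_1=\dots=S_a=0$. Then $u$ has at least $a+2$ distinct entries, and the differentials of $S_1,\dots,S_a$ with respect to $u$ are linearly independent.
\end{lemma}

\begin{proof}
If there were at most $a+1$ distinct entries, the Vandermonde determinant would show that the $\rho_i$ sum to zero on each level set of $u$. This contradicts non-resonance. It follows that the matrix $(\rho_iu_i^{j-1})$, $1\leq j\leq a$, has rank $a$.
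\end{proof}

We label the marked points of $\Mbar{0}{8}$ by $x,y,z,p_1,\dots,p_5$, and also write $p_6=z$. For a set $I$ of marked points, $\delta_I$ denotes the boundary divisor separating $I$ from its complement. Its \emph{open stratum} is the locus of curves with exactly one node.

\subsection{The signature $(1,3,-1^6)$}
Consider differentials with a simple zero at $x$, a triple zero at $y$ and simple poles at $p_1,\dots,p_6$. In a coordinate with $y=\infty$ and $p_i=u_i$, the residues are proportional to
\begin{equation}\label{eq:rho}
\rho_i=\frac{u_i-x}{\prod_{j\neq i}(u_i-u_j)},\qquad 1\leq i\leq 6.
\end{equation}
They define the residue map
\[
f:\Mbar{0}{8}\dashrightarrow\PP^4=\Big\{\sum\rho_i=0\Big\}\subset\PP^5 .
\]
Let $U\subset\PP^4$ be the non-resonant locus. For $\rho\in U$, Lemma~\ref{lem:vand} shows that
\[
C_\rho=\{u\in\PP(\CC^6/\CC\one)\mid S_1=S_2=S_3=0\}
\]
is a smooth complete intersection of a quadric and a cubic in $\PP^3$, that is, a canonical curve of genus four.

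Let $X^\circ\subset\Mbar{0}{8}$ be the union of $\M{0}{8}$ with the open strata of $\delta_{xy}$ and of the $\delta_{xp_ip_j}$ for $1\leq i<j\leq6$. The next statement is a case of~\cite[Theorem 1.2]{Mullane}, with the boundary divisors that meet the general fibre made explicit.

\begin{proposition}\label{prop:f}
The map $f$ is a morphism on $X^\circ$, and this morphism is proper over $U$. Its fibre over a general point $\rho$ is isomorphic to $C_\rho$. The restriction of $f$ to $\delta_{xy}$ is generically finite.
\end{proposition}

\begin{proof}
By~\eqref{eq:rho} the ratios $\rho_i/\rho_j$ are units on $\M{0}{8}$, and they have order zero along each boundary divisor meeting $X^\circ$. Hence $f$ is a morphism on $X^\circ$.

For properness, take an arc in $\Mbar{0}{8}$ with general point in $\M{0}{8}$, along which $\rho\to\rho^0\in U$. We must show that its limit lies in $X^\circ$. After affine changes of coordinate we may assume $u\to u^0\notin\CC\one$. Then $u^0\in C_{\rho^0}$, so $u^0$ has at least five distinct entries. Write
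\[
\sum_i\frac{\rho_i}{w-u_i}=\frac{R(w)}{\prod_i(w-u_i)},
\]
where $R$ is linear with root $x$. The limit $R^0$ of $R$ satisfies $R^0(u_i^0)=\rho_i^0\prod_{j\neq i}(u_i^0-u_j^0)$, so it is not zero. If the $u_i^0$ are distinct, then $x$ tends to a point of $\PP^1$ different from all of them, and the limit lies in $\M{0}{8}$ or in the open stratum of $\delta_{xy}$. If $u_i^0=u_j^0$, then $x\to u_i^0$, and~\eqref{eq:rho} gives
\[
\frac{u_i-x}{u_j-x}\longrightarrow-\frac{\rho_i^0}{\rho_j^0}\notin\{0,1,\infty\}.
\]
So the limit lies in the open stratum of $\delta_{xp_ip_j}$.

For $\rho\in U$, the fibre of $f$ in $\M{0}{8}$ is an open subset of $C_\rho$. Hence $f$ is dominant. Its general fibre in $X^\circ$ is a smooth projective curve with no component in the boundary, and so is isomorphic to $C_\rho$.

Finally, $S_4$ vanishes at some point of $C_\rho$. By Lemma~\ref{lem:vand} this point has six distinct entries, so it gives a point of the open stratum of $\delta_{xy}$ over $\rho$. Thus the fourfold $\delta_{xy}$ dominates $\PP^4$.
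\end{proof}

\begin{lemma}\label{lem:moduli}
The map $U\to\mathcal{M}_4$, $\rho\mapsto[C_\rho]$, has finite fibres.
\end{lemma}

\begin{proof}
Let $G_\rho$ be the restriction of the cubic form $S_3$ to the hyperplane $\{S_1=0\}\subset\CC^6$. Write $u=u_0\one+v$, with $v$ in a complement of $\CC\one$ in this hyperplane. Then
\[
G_\rho=3u_0S_2(\rho,v)+S_3(\rho,v).
\]
An isomorphism $C_\rho\cong C_{\rho'}$ of canonical curves is linear in $v$. It pulls back the equations of $C_{\rho'}$ to $aS_2$ and $bS_3+\ell S_2$, where $a,b\in\CC^*$ and $\ell$ is a linear form. Setting $u_0'=(bu_0-\ell/3)/a$ extends it to a linear isomorphism pulling back $G_{\rho'}$ to $bG_\rho$.

In the coordinates $\xi_i=\rho_iu_i$ we have $G_\rho=\sum\rho_i^{-2}\xi_i^3$ on the fixed hyperplane $\Lambda=\{\sum\xi_i=0\}$. The polar quadric of a point $\xi\in\Lambda$ is $\sum\rho_i^{-2}\xi_i\eta_i^2$, with $\eta\in\Lambda$. If $\xi$ has $k$ non-zero coordinates, this quadric has rank $k$ when $k\leq5$ and rank at least four when $k=6$. So it has rank two exactly at the fifteen points $[e_i-e_j]$, whatever $\rho$ is.

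The isomorphism therefore permutes these fifteen points. Only the identity of $\operatorname{PGL}(\Lambda)$ fixes all of them, so the isomorphism lies in a fixed finite group. Given $\rho$, this leaves finitely many possibilities for $G_{\rho'}$ up to scale. The six cubes $\xi_i^3$ are linearly independent on $\Lambda$, so there are finitely many possibilities for $\rho'$.
\end{proof}

\subsection{The signature $(1^3,-1^5)$}\label{sec:pent}
Now consider differentials with simple zeros at $x,y,z$ and simple poles at $p_1,\dots,p_5$, and denote their residues by $r=(r_1,\dots,r_5)$. In a coordinate with $x=0$, $y=\infty$ and $p_i=t_i$, the pair $(r,t)$ lies in
\[
\HH=\Big\{(r,t)\in\CC^5\times(\CC^*)^5\ \Big|\ \sum r_it_i^{-1}=\sum r_i=\sum r_it_i=0\Big\}.
\]
For real $r$ and $|t_i|=1$, the vectors $r_it_i$ are the sides of a plane pentagon.

Every component of $\HH$ has dimension at least seven. The part where $t$ has at most two distinct entries has dimension five, and the rest is a rank two vector bundle over an open subset of $(\CC^*)^5$. So $\HH$ is irreducible of dimension seven. Its general point is given by
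\begin{equation}\label{eq:r}
r_i=\frac{\lambda\, t_i(t_i-z)}{\prod_{j\neq i}(t_i-t_j)},
\end{equation}
and $(\lambda,z,t)$ are birational coordinates on $\HH$, with
\begin{equation}\label{eq:S2}
S_2(r,t)=\lambda,\qquad S_{-2}(r,t)=-\frac{\lambda z}{t_1\cdots t_5}.
\end{equation}
Thus $\Mbar{0}{8}$ is birational to the quotient of $\HH$ by the separate scalings of $r$ and $t$.

We will also need the loci where zeros collide. Let $B$ be the non-resonant locus in $\PP^3=\{\sum r_i=0\}\subset\PP^4$, and set
\[
Q=\{(r,u)\in B\times\PP(\CC^5/\CC\one)\mid S_1=S_2=0\},\qquad V=\{S_3=0\}\subset Q.
\]
By Lemma~\ref{lem:vand}, $Q\to B$ is a smooth conic bundle and $V\to B$ is finite \'etale of degree six. On $V$ the $u_i$ are distinct, and $r_i$ is proportional to $1/\prod_{j\neq i}(u_i-u_j)$. So $V$ is a graph over an open subset of $\PP(\CC^5/\CC\one)$, and is irreducible.

Let $Q^\circ\subset Q\setminus V$ be the open set where the $u_i$ are distinct. A point of $Q^\circ$ gives a differential with a double zero at $\infty$ and one further zero $z$. This identifies $Q^\circ$ with a dense open subset of the open stratum $\M{0}{7}$ of $\delta_{xy}$. By Proposition~\ref{prop:f} we obtain a generically finite morphism $f:Q^\circ\to\PP^4$.

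\section{Curve fibrations and birational geometry}\label{sec:birat}

\subsection{Negative divisors}
Let $X$ be a smooth projective variety. We first record the standard consequences of~\eqref{eq:neg}.

\begin{lemma}\label{lem:neg}\leavevmode
\begin{enumerate}
\item A negative prime divisor $D$ is rigid and spans an extremal ray of $\Effbar(X)$. No other prime divisor spans this ray.
\item A set of prime divisors whose classes span a dense subcone of $\Effbar(X)$ contains every negative prime divisor.
\item Given $\xi\in\Effbar(X)$, only finitely many prime divisors $D$ admit a class $\alpha$ that satisfies both~\eqref{eq:neg} and $\alpha\cdot\xi<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $K$ be the closed cone spanned by the prime divisors other than $D$. Then $\alpha\geq0$ on $K$, so $D\notin K$. This proves (2) and the last assertion of (1).

As $\Effbar(X)$ contains no line, $\RR_{\geq0}D+K$ is closed and so equals $\Effbar(X)$. Suppose $D\equiv aD+\zeta$ with $a\geq0$ and $\zeta\in K$. Intersecting with $\alpha$ gives $a\geq1$, and then $(a-1)D+\zeta\equiv0$ gives $a=1$ and $\zeta=0$. Applied to a decomposition of $D$ in $\Effbar(X)$, this proves extremality. Applied to a member of $|kD|$, it proves rigidity.

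For (3), suppose that $D_1,\dots,D_m$ are such divisors, with classes $\alpha_1,\dots,\alpha_m$. After adding a small ample class to $\xi$ we may assume that $\xi$ is effective. By Carath\'eodory's theorem it is a non-negative combination of at most $\dim N^1(X)$ prime divisors. Each $D_i$ is among them because $\alpha_i\cdot\xi<0$. Hence $m\leq\dim N^1(X)$.
\end{proof}

By a \emph{curve fibration} we mean a dominant rational map $F:X\dashrightarrow\PP^N$, with $N=\dim X-1$, that restricts to a proper morphism $X_0\to U_0$ with connected fibres between dense open subsets. The next proposition is a form of Zariski's lemma; compare the divisors of insufficient fibre type in~\cite[Chapter III]{Nakayama}.

\begin{proposition}\label{prop:zariski}
Let $F:X\dashrightarrow\PP^N$ be a curve fibration. If two distinct prime divisors $D,E\subset X$ both have dense image in the same hypersurface $Y\subset\PP^N$, then $D$ is negative.
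\end{proposition}

\begin{proof}
Choose a birational morphism $\pi:X'\to X$ from a smooth projective variety, an isomorphism over $X_0$, such that $F'=F\circ\pi$ is a morphism. The fibres of $F'$ are connected. Properness gives $F'^{-1}(U_0)=X_0$, so no $\pi$-exceptional divisor dominates $\PP^N$. Let $H=F'^*\OO(1)$ and let $E'$ be the strict transform of $E$. Let $G_0,\dots,G_k$ be the prime divisors other than $E'$ with image $Y$, where $G_0$ is the strict transform of $D$.

The preimage of a general line is a smooth surface fibred over that line. The $G_i$ restrict to non-zero effective divisors on this surface with no common components. These are supported in the fibres over points of $Y$, and each such fibre has a further component lying in $E'$. By Zariski's lemma the matrix $(G_i\cdot G_j\cdot H^{N-1})$ is negative definite. Its off-diagonal entries are non-negative, so all entries of its inverse are non-positive. Hence there are $c_j\geq0$ such that $\alpha'=\sum c_jG_j\cdot H^{N-1}$ satisfies
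\[
\alpha'\cdot G_0=-1,\qquad \alpha'\cdot G_i=0\quad(1\leq i\leq k).
\]
Any other prime divisor $G\subset X'$ has $\alpha'\cdot G\geq0$, since $H$ is nef. Equality holds if $F'(G)$ does not contain $Y$, because the image of $G\cap G_j$ then has dimension at most $N-2$. In particular $\alpha'$ vanishes on every $\pi$-exceptional divisor. So $\alpha=\pi_*\alpha'$ satisfies~\eqref{eq:neg}.
\end{proof}

\subsection{Divisors of general type}
Let $g\geq2$, and let $\psi$ be the $\QQ$-line bundle on the coarse space $\overline{M}_{g,1}$ given by the relative dualising sheaf of the universal stable curve. We use the following three results.
\begin{itemize}
\item The class $\psi$ is nef, and it is big on every subvariety that is not contained in the boundary~\cite[Theorem 0.4]{Keel}.
\item A divisor on a smooth projective variety that is not pseudo-effective has negative degree on some covering family of curves~\cite{BDPP}.
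\item Let $C$ be an irreducible curve on a smooth projective variety $Y$ with $K_Y\cdot C<0$, and let $H$ be nef. Then each point of $C$ lies on a rational curve of $H$-degree at most $2\dim Y\,(H\cdot C)/(-K_Y\cdot C)$. See~\cite{MM} and~\cite[Theorem II.5.8]{Kollar}.
\end{itemize}
The next lemma is well known; compare~\cite{Viehweg,CHM}.

\begin{lemma}\label{lem:psi}
Let $p:D\to Y$ be a surjective morphism of smooth projective varieties whose general fibre is a connected curve of genus $g\geq 2$. Suppose that the classifying map $\varphi:D\dashrightarrow\overline{M}_{g,1}$ is a morphism. Then $K_D-p^*K_Y-\varphi^*\psi$ is $\QQ$-linearly equivalent to an effective $\QQ$-divisor.
\end{lemma}

\begin{proof}
For $k$ sufficiently divisible, there is a natural isomorphism $\varphi^*\OO(k\psi)\otimes p^*\omega_Y^{k}\to\omega_D^{k}$ over a dense open subset of $Y$. We show that it has no pole along a prime divisor $P$ that does not dominate $Y$. Let $s$ and $\eta$ be local generators of $\OO(k\psi)$ and $\omega_Y$ at the images of the generic point of $P$. We must prove $\ord_P(s\eta^k)\geq0$.

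The valuation $\ord_P$ restricts to a positive multiple of a divisorial valuation of $\CC(Y)$. Let $R$ be the valuation ring of the latter, and note that $\eta$ is regular there. Take a finite extension of $\CC(Y)$ over which the generic fibre has stable reduction at all places above $R$, and let $P'$ be a divisor over $P$ on the normalised base change. It determines a valuation ring $R'$ over $R$, with uniformiser $\tau$. Let $e$ and $e'$ be the ramification indices of $R'$ over $R$ and of $P'$ over $P$. Then $e'\leq e$ by Abhyankar's lemma.

The stable model over $R'$ has singularities of the form $ab=\tau^m$, which are canonical. On this model $s$ is a section of the $k$th power of the relative dualising sheaf that is regular at the centre of $P'$, and $\eta$ is divisible by $\tau^{e-1}$. Therefore
\[
e'\ord_P(s\eta^k)+k(e'-1)=\ord_{P'}(s\eta^k)\geq k(e-1),
\]
and so $\ord_P(s\eta^k)\geq0$.
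\end{proof}

Call an irreducible hypersurface $Y\subset\PP^N$, with $N\geq 2$, \emph{$d$-sparse} if it has a dense open subset that meets no irreducible curve $T\subset Y$ of degree at most $d$. Taking plane sections shows that a $d$-sparse hypersurface has degree greater than $d$.

\begin{proposition}\label{prop:volume}
Let $p:\mathcal{C}\to W$ be a smooth projective family of connected curves of genus $g\geq2$ over a dense open subset $W\subset\PP^N$, with $N\geq2$. Suppose that $W\to\mathcal{M}_g$ is generically finite onto its image. Then there are a dense open subset $W'\subset W$ and a constant $\varepsilon>0$ such that
\[
\vol\big(p^{-1}(Y\cap W)\big)\geq\varepsilon^N\deg Y
\]
for every $(2N/\varepsilon)$-sparse hypersurface $Y$ that meets $W'$.
\end{proposition}

\begin{proof}
Choose a smooth projective compactification $\overline{\mathcal{C}}$ with morphisms $p:\overline{\mathcal{C}}\to\PP^N$ and $\varphi:\overline{\mathcal{C}}\to\overline{M}_{g,1}$. Write $H$ for any pullback of $\OO_{\PP^N}(1)$. The map $\varphi$ is generically finite onto its image, so $\varphi^*\psi$ is big by Keel's theorem. Hence for small rational $\varepsilon>0$ we can write
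\[
\varphi^*\psi\sim_\QQ A+2\varepsilon H+Z,
\]
where $Z$ is effective and $A$ is ample of degree at least $\varepsilon$ on the fibres over $W$. Let $W'\subset W$ be the open set of points whose fibre is not contained in the support of $Z$.

Let $Y$ be as in the statement, and let $Y'\to Y$ be a resolution. We claim that $K_{Y'}+\varepsilon H$ is pseudo-effective. Otherwise there is a covering family of curves $C$ with $-K_{Y'}\cdot C>\varepsilon H\cdot C\geq 0$. A general point of $Y'$ then lies on a rational curve of $H$-degree at most $2(N-1)/\varepsilon$, which contradicts sparseness.

Let $D$ be a smooth projective model of $p^{-1}(Y\cap W)$ with morphisms to $Y'$ and $\overline{\mathcal{C}}$. It has dimension $N$. The pullback of $Z$ to $D$ is effective because $Y$ meets $W'$. By Lemma~\ref{lem:psi} and the claim,
\[
K_D-(A+\varepsilon H)\sim_\QQ(K_D-p^*K_{Y'}-\varphi^*\psi)+p^*(K_{Y'}+\varepsilon H)+Z
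\]
is pseudo-effective on $D$. As $A$ and $H$ are nef on $D$, we obtain
\[
\vol(D)\geq(A+\varepsilon H)^N\geq\varepsilon^{N-1}A\cdot H^{N-1}\geq\varepsilon^N\deg Y.\qedhere
\]
\end{proof}

\section{Foldings and twists of the residue map}\label{sec:fold}

\subsection{Foldings}
For $1\leq i<j\leq5$, the \emph{folding} $\sigma_{ij}$ fixes $r$ and the $t_k$ with $k\neq i,j$, and sends
\begin{equation}\label{eq:fold}
(t_i,t_j)\longmapsto(\theta t_j,\theta t_i),\qquad \theta=\frac{r_it_i+r_jt_j}{r_it_j+r_jt_i}.
\end{equation}
It is a regular involution of the open subset of $\CC^5\times(\CC^*)^5$ where the numerator and denominator of $\theta$ are non-zero. This subset meets $\HH$, since $r_i/r_j$ depends on $z$ in~\eqref{eq:r}. The folding preserves $r_it_i+r_jt_j$ and $r_it_i^{-1}+r_jt_j^{-1}$, and it commutes with both scalings. It therefore induces a birational involution of $\Mbar{0}{8}$. Let $\Gamma$ be the group generated by these involutions.

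Put $\Delta(t)=\prod_{i<j}(t_i-t_j)$ and $dt=dt_1\wedge\dots\wedge dt_5$. In the coordinate with $(x,z,y)=(0,1,\infty)$, define the rational pluricanonical form
\[
\Omega=\frac{(dt)^{\otimes5}}{\Delta(t)\prod_it_i^2(t_i-1)^2}
\]
on $\Mbar{0}{8}$.

\begin{lemma}\label{lem:form}
Every element of $\Gamma$ preserves $\Omega$ up to sign.
\end{lemma}

\begin{proof}
The folding $\sigma_{ij}$ inverts $t_i/t_j$, and $\theta$ depends only on $r$ and $t_i/t_j$. So $\sigma_{ij}$ changes the sign of $dr_1\wedge\dots\wedge dr_5\wedge dt/(t_1\cdots t_5)$. It fixes the three functions $S_{-1},S_0,S_1$ that define $\HH$, so it also changes the sign of the Poincar\'e residue $\Theta$ of this form divided by $S_{-1}S_0S_1$.

The linear map $r\mapsto(S_{-2},\dots,S_2)$ has determinant $\pm\Delta(t)/\prod t_i^2$. By~\eqref{eq:S2} and~\eqref{eq:r},
\[
\Theta=\pm\frac{\lambda\,d\lambda\wedge dz\wedge dt}{\Delta(t)},\qquad r_1\cdots r_5=\pm\frac{\lambda^5\prod_i t_i(t_i-z)}{\Delta(t)^2}.
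\]
Hence the form
\begin{equation}\label{eq:homog}
\frac{\Theta^{\otimes5}}{(r_1\cdots r_5)^2}=\pm\frac{(d\log\lambda\wedge dz\wedge dt)^{\otimes5}}{\Delta(t)\prod_it_i^2(t_i-z)^2}
\end{equation}
is preserved up to sign. It is invariant under both scalings, and its contraction with the two vector fields that generate them is $\pm\Omega$.
\end{proof}

For a divisorial valuation $v$ of the function field of $\Mbar{0}{8}$, put
\[
a(v)=1+\tfrac15\ord_v\Omega .
\]
By Lemma~\ref{lem:form} the function $a$ is $\Gamma$-invariant. It equals $1$ on every prime divisor that meets $\M{0}{8}$.

Every boundary divisor can be written as $\delta_I$ with $y\notin I$. Suppose that $I$ contains $k$ of the points $x,z$ and $l$ of the points $p_1,\dots,p_5$. Their collision has codimension $k+l-1$ in the coordinates $(z,t)$, and the denominator on the right of~\eqref{eq:homog} has multiplicity $2kl+\binom l2$ there. Therefore
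\[
5\,a(\delta_I)=5(k+l-1)-2kl-\binom{l}{2},
\]
which takes the following values.
\[
\begin{array}{c|cccccc}
 &l=0&l=1&l=2&l=3&l=4&l=5\\ \hline
k=0& & &4&7&9&10\\
k=1& &3&5&6&6&5\\
k=2&5&6&6&5&3&
\end{array}
\]
In particular $a\geq3/5$ on every prime divisor of $\Mbar{0}{8}$, and for distinct $i,j\leq5$ we have
\begin{equation}\label{eq:values}
a(\delta_{xy})=a(\delta_{xp_ip_j})=1,\qquad a(\delta_{xzp_i})=\tfrac65,\qquad a(\delta_{xyz})=2.
\end{equation}

\begin{lemma}\label{lem:disc}
Every divisorial valuation with $a(v)=1$ is given by a prime divisor on $\Mbar{0}{8}$. Only finitely many divisorial valuations have $a(v)=6/5$.
\end{lemma}

\begin{proof}
Suppose that the centre of $v$ has codimension $m\geq2$. At its generic point choose local parameters $w_1,\dots,w_m$ that include equations of all boundary divisors through it. Let $a_i$ be the value of $a$ on $\{w_i=0\}$, and let $a_0$ be the log discrepancy of $v$ over the smooth variety $\Mbar{0}{8}$. Then
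\[
a(v)=\Big(a_0-\sum_{i=1}^m v(w_i)\Big)+\sum_{i=1}^m a_iv(w_i).
\]
The bracket is non-negative, since a reduced normal crossings pair is log canonical~\cite[Corollary 2.31]{KM}. So $a(v)\geq3m/5\geq6/5$, which proves the first statement.

Equality forces $m=2$, $a_1=a_2=3/5$, $v(w_1)=v(w_2)=1$ and $a_0=2$. The centre is then a boundary stratum of codimension two, and $a_0=2$ means that $v$ is the exceptional divisor of its blow-up. There are finitely many such strata and finitely many boundary divisors, which proves the second statement.
\end{proof}

Let $\Gamma_0\subset\Gamma$ be the subgroup that fixes every valuation with $a(v)=6/5$. By Lemma~\ref{lem:disc} it is normal of finite index.

\begin{proposition}\label{prop:twist}
For every $\gamma\in\Gamma_0$, the map $f\circ\gamma:\Mbar{0}{8}\dashrightarrow\PP^4$ is a curve fibration.
\end{proposition}

\begin{proof}
By~\eqref{eq:values}, every prime divisor that meets $X^\circ$ has $a=1$ or $a=6/5$. In the first case $\gamma^{-1}$ maps it birationally onto a prime divisor of $\Mbar{0}{8}$, by Lemma~\ref{lem:disc}. In the second case $\gamma^{-1}$ maps it birationally to itself. Hence $\gamma^{-1}$ restricts to an open immersion $X^\circ\setminus Z\to\Mbar{0}{8}$ for a closed subset $Z$ of dimension at most three.

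The image $f(Z)$ is not dense in $\PP^4$, so there is a dense open subset $U_0\subset U$ that misses it. Let $X_0$ be the image under $\gamma^{-1}$ of $X^\circ\cap f^{-1}(U_0)$. By Proposition~\ref{prop:f}, $f\circ\gamma:X_0\to U_0$ is proper with connected fibres.
\end{proof}

\subsection{The action where two zeros meet}
For $r\in B$ let $L_r=\{u\in\CC^5/\CC\one\mid S_1=0\}$. The form $\langle u,u'\rangle=\sum r_iu_iu_i'$ is non-degenerate on this three-dimensional space, and its isotropic conic is the fibre of $Q$ over $r$. Let $\bar\sigma_{ij}$ be the automorphism of $Q$ over $B$ given by the reflection of $L_r$ in the vector $v_{ij}=e_i/r_i-e_j/r_j$. Explicitly, it fixes the $u_k$ with $k\ne i,j$ and sends
\begin{equation}\label{eq:refl}
(u_i,u_j)\longmapsto\Big(\frac{(r_i-r_j)u_i+2r_ju_j}{r_i+r_j},\ \frac{2r_iu_i+(r_j-r_i)u_j}{r_i+r_j}\Big).
\end{equation}
If $\gamma$ is a word in the $\sigma_{ij}$, we write $\bar\gamma$ for the same word in the $\bar\sigma_{ij}$.

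\begin{lemma}\label{lem:image}
If $\bar\gamma(V)$ meets $Q^\circ$, then the image of $\delta_{xyz}$ under $f\circ\gamma$ has the same closure as $f(\bar\gamma(V)\cap Q^\circ)$.
\end{lemma}

\begin{proof}
Use a coordinate with $y=\infty$, $x=-1/\epsilon$ and $p_i=u_i$, so that $t_i=1+\epsilon u_i$. The folding~\eqref{eq:fold} fixes $r$ and $\epsilon$, and it sends
\[
(u_i,u_j)\longmapsto\big(u_j+\beta(1+\epsilon u_j),\ u_i+\beta(1+\epsilon u_i)\big),\qquad
\beta=\frac{(r_i-r_j)(u_i-u_j)}{r_i+r_j+\epsilon(r_iu_j+r_ju_i)}.
\]
For $r\in B$ this expression is regular at $\epsilon=0$, where it reduces to~\eqref{eq:refl}.

Approach a general point of $\delta_{xyz}$ along a general arc. We can choose the coordinate so that the $u_i$ have distinct limits while $x,z\to\infty$. Then $\epsilon\to0$, and $(r,u)$ tends to a general point $v\in V$. Along the image of the arc under $\gamma$ we therefore have $\epsilon\to0$ and $(r,u)\to\bar\gamma(v)\in Q^\circ$. The zeros of $\sum r_i\,dw/(w-u_i)$ vary continuously, so the image arc converges to the point $\bar\gamma(v)$ of the open stratum of $\delta_{xy}$. The map $f$ is regular at that point, and $f\circ\gamma$ is regular at a general point of $\delta_{xyz}$. The lemma follows.
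\end{proof}

We use the three elements
\[
\gamma_1=\sigma_{24}\sigma_{34},\qquad\gamma_2=\sigma_{14}\sigma_{34},\qquad\gamma_3=\sigma_{14}\sigma_{24}.
\]
For $\{i,j,k\}=\{1,2,3\}$, the rotation $\bar\gamma_j$ of $L_r$ has eigenvalues $s_j,1,s_j^{-1}$, where
\begin{equation}\label{eq:kappa}
s_j+s_j^{-1}=4\kappa_j-2,\qquad
\kappa_j=\frac{\langle v_{i4},v_{k4}\rangle^2}{\langle v_{i4},v_{i4}\rangle\langle v_{k4},v_{k4}\rangle}=b_ib_k,\qquad b_i=\frac{r_i}{r_i+r_4}.
\end{equation}
The functions $b_1,b_2,b_3$ are nowhere zero on $B$ and determine $r$. Hence the morphism $(\kappa_1,\kappa_2,\kappa_3):B\to\CC^3$ has finite fibres. In particular no $\kappa_j$ is constant.

\subsection{Heights}
Let $T$ be a smooth projective curve. The \emph{height} $h(\xi)$ of a rational map $\xi$ from $T$ to a projective space is the degree of $\xi^*\OO(1)$. It is a non-negative integer, and it is zero only when $\xi$ is constant. Rational functions are regarded as maps to $\PP^1$. We use the following standard fact.

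\begin{lemma}\label{lem:finite}
Let $Z$ be a variety in a projective space, and let $\phi:Z\dashrightarrow\PP^N$ be generically finite onto its image. There are a constant $c$ and a dense open subset $Z'\subset Z$ such that $h(\xi)\leq c\,h(\phi\circ\xi)$ for every $T$ and every $\xi:T\dashrightarrow Z$ whose image meets $Z'$.
\end{lemma}

\begin{proof}
On a smooth projective model of the graph of $\phi$, the class $\phi^*\OO(1)$ is big. So $\phi^*\OO(c)\otimes\OO_Z(-1)$ has a non-zero section for some $c$. Take for $Z'$ an open set over which the model is an isomorphism and the section has no zeros.
\end{proof}

\begin{lemma}\label{lem:height}
There are a constant $c$ and a dense open subset $Q'\subset Q$ such that
\[
\big|\,h(\bar\gamma_j^{\,m}u)-|m|\,h(\kappa_j)\,\big|\leq c\,\big(h(r)+h(u)\big)
\]
for $j=1,2,3$, every $m\in\ZZ$, and every map $(r,u):T\dashrightarrow Q$ whose image meets $Q'$.
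\end{lemma}

\begin{proof}
We may treat each $j$ separately. There is a finite \'etale cover $B'$ of a dense open subset of $B$ on which $s=s_j$ is a regular function and $L_r$ has a regular eigenbasis $e_+,e_0,e_-$. Write $u=a_+e_++a_0e_0+a_-e_-$. A smooth conic spans its plane, so after removing a proper closed subset of $Q$ we may assume $a_+a_0a_-\neq0$.

Replacing $T$ by a finite cover multiplies all heights by the same number, so we may assume that $r$ lifts to $B'$. The change of basis and its inverse involve finitely many regular functions on $B'$. After shrinking the open subset of $B$, Lemma~\ref{lem:finite} shows that these have height $O(h(r))$ on $T$. Thus $h(a_+:a_0:a_-)=O(h(r)+h(u))$, and
\begin{align*}
h(\bar\gamma_j^{\,m}u)&=h(s^ma_+:a_0:s^{-m}a_-)+O(h(r))\\
&=h(s^m:1:s^{-m})+O(h(r)+h(u)).
\end{align*}
The implied constants do not depend on $m$, on $T$ or on the map. Finally, $h(s^m:1:s^{-m})=2|m|\,h(s)=|m|\,h(\kappa_j)$ by~\eqref{eq:kappa}.
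\end{proof}

Define the \emph{degree} of an irreducible curve in $Q$ to be $h(r)+h(u)$, computed on its smooth projective model. This is its degree in the Segre embedding.

\begin{proposition}\label{prop:nocurves}
Let $d>0$ and let $Z\subsetneq Q$ be closed. There is a word $\gamma=\gamma_3^{m_3}\gamma_2^{m_2}\gamma_1^{m_1}$ in $\Gamma_0$ such that $\bar\gamma(V)\not\subset Z$, and some dense open subset of $\bar\gamma(V)$ meets no irreducible curve in $\bar\gamma(V)$ of degree at most $d$.
\end{proposition}

\begin{proof}
Let $c$ and $Q'$ be as in Lemma~\ref{lem:height}. Define $d_3=d$ and $d_{j-1}=c(d+d_j)$ for $j=3,2,1$. These numbers do not depend on the exponents. Put $V_0=V$. We choose $m_1,m_2,m_3$ in this order, and set $V_j=\bar\gamma_j^{\,m_j}(V_{j-1})$.

Suppose that $V_{j-1}$ has been defined. It is irreducible and finite \'etale of degree six over $B$. By Lemma~\ref{lem:finite} there is a constant $c_{j-1}$ such that $h(u)\leq c_{j-1}h(r)$ for all maps $T\dashrightarrow V_{j-1}$ that meet a dense open subset $V'_{j-1}$.

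For very general $r$ the eigenvalue $s_j$ is not a root of unity. Then $\bar\gamma_j$ has only two periodic points on the conic over $r$, so no non-trivial power of it preserves the six points of $V_{j-1}$. The prime divisors $\bar\gamma_j^{\,m}(V_{j-1})$ of $Q$ are therefore pairwise distinct, and all but finitely many of them meet $Q'\setminus Z$. Choose $m_j$ divisible by the index of $\Gamma_0$ such that $V_j$ meets $Q'\setminus Z$ and
\begin{equation}\label{eq:m}
m_j>c_{j-1}d+d_{j-1}.
\end{equation}

Consider the points of $V_3$ whose corresponding points in $V_j$ lie in $V_j'$ for $0\leq j\leq2$ and in $Q'$ for $1\leq j\leq 3$. They form a dense open subset. Suppose that it meets an irreducible curve in $V_3$ of degree at most $d$. Let $T$ be the smooth projective model of this curve, and let $(r,u^{(j)}):T\dashrightarrow V_j$ be the corresponding maps. Then $h(r)\leq d$ and $h(u^{(3)})\leq d_3$.

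Assume that $h(u^{(j)})\leq d_j$ for some $j\geq1$. Lemma~\ref{lem:height} with $m=-m_j$ gives
\[
\big|\,h(u^{(j-1)})-m_jh(\kappa_j)\,\big|\leq d_{j-1}.
\]
Since $h(u^{(j-1)})\leq c_{j-1}d$, the inequality~\eqref{eq:m} forces $h(\kappa_j)=0$. It follows that $h(u^{(j-1)})\leq d_{j-1}$. By descending induction, $\kappa_3,\kappa_2,\kappa_1$ are all constant on $T$, and hence so is $r$. This is impossible because $V_3\to B$ is finite.
\end{proof}

\section{Extremal rays of the effective cone of $\Mbar{0}{n}$}\label{sec:eff}

\subsection{Eight points}
We first transfer Proposition~\ref{prop:nocurves} to the base of the residue map.

\begin{proposition}\label{prop:sparse}
Let $d>0$ and let $W'\subset\PP^4$ be a dense open subset. There is $\gamma\in\Gamma_0$ such that the closure of the image of $\delta_{xyz}$ under $f\circ\gamma$ is a $d$-sparse hypersurface that meets $W'$.
\end{proposition}

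\begin{proof}
The morphism $f:Q^\circ\to\PP^4$ is generically finite. Choose a dense open subset $Q''\subset Q^\circ\cap f^{-1}(W')$ on which $f$ has finite fibres, of cardinality at most $e$ say, and on which Lemma~\ref{lem:finite} holds for $f$ with a constant $c>0$. Apply Proposition~\ref{prop:nocurves} with the bound $ced$ and with $Z=Q\setminus Q''$. We obtain $\gamma\in\Gamma_0$ and a dense open subset $V''$ of $\bar\gamma(V)\cap Q''$ that contains no irreducible curve of degree at most $ced$.

The closure $Y$ of $f(V'')$ is an irreducible hypersurface that meets $W'$. By Lemma~\ref{lem:image} it is the closure of the image of $\delta_{xyz}$. The set $f(V'')$ contains a dense open subset of $Y$. An irreducible curve $T_0\subset Y$ that meets this open subset is dominated by an irreducible curve $T\subset V''$, through a map of degree at most $e$. Then $ced<\deg T\leq ce\deg T_0$, so $\deg T_0>d$.
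\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gentype}]
Let $W\subset U$ be a dense open subset over which $f:X^\circ\to\PP^4$ is smooth, with connected fibres that all meet $\M{0}{8}$. By Proposition~\ref{prop:f} and Lemma~\ref{lem:moduli} we may apply Proposition~\ref{prop:volume}, which gives $W'\subset W$ and $\varepsilon>0$. Choose $d\geq\max\{8/\varepsilon,\,c/\varepsilon^4\}$. Let $\gamma\in\Gamma_0$ and the hypersurface $Y$ be given by Proposition~\ref{prop:sparse}.

Let $D_Y\subset\Mbar{0}{8}$ be the closure of the union of the fibres over $Y\cap W$. It is a prime divisor, and
\[
\vol(D_Y)\geq\varepsilon^4\deg Y>\varepsilon^4d\geq c.
\]
It meets $\M{0}{8}$, so $a(D_Y)=1$. By Lemma~\ref{lem:disc}, $\gamma^{-1}$ maps $D_Y$ birationally onto a prime divisor $D\subset\Mbar{0}{8}$ with $a(D)=1$. In particular $D\neq\delta_{xyz}$, by~\eqref{eq:values}.

By Proposition~\ref{prop:twist} the map $f\circ\gamma$ is a curve fibration, and under it both $D$ and $\delta_{xyz}$ have dense image in $Y$. Proposition~\ref{prop:zariski} shows that $D$ is negative. Since $\vol(D)=\vol(D_Y)>c$, this proves the theorem.
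\end{proof}

\subsection{More points}

\begin{lemma}\label{lem:pull}
Let $\pi:\Mbar{0}{n+1}\to\Mbar{0}{n}$ be a forgetful morphism, and let $D$ be a negative prime divisor that meets $\M{0}{n}$. Then $\pi^*D$ is a negative prime divisor that meets $\M{0}{n+1}$, and it is birational to $D\times\PP^1$.
\end{lemma}

\begin{proof}
The morphism $\pi$ is flat, and over $\M{0}{n}$ it is a trivial $\PP^1$-bundle. So only negativity needs proof. Let $\alpha$ satisfy~\eqref{eq:neg} for $D$, and let $A$ be very ample on $\Mbar{0}{n+1}$. The linear form $G\mapsto\alpha\cdot\pi_*(G\cdot A)$ is negative on $\pi^*D$. If $G\neq\pi^*D$ is prime, then its intersection with a general member of $|A|$ has no component in $\pi^*D$. So $\pi_*(G\cdot A)$ is represented by an effective divisor that does not contain $D$, and the form is non-negative on $G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
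By Theorem~\ref{thm:gentype} there are negative prime divisors $D_1,D_2,\dots$ on $\Mbar{0}{8}$ of general type and with strictly increasing volumes. They meet $\M{0}{8}$, because boundary divisors are rational. By Lemma~\ref{lem:pull}, their pullbacks to $\Mbar{0}{n}$ are negative prime divisors birational to $D_i\times\PP^{n-8}$.

As $D_i$ is not uniruled, it is the base of the maximal rationally connected fibration of $D_i\times\PP^k$ for every $k$. The $D_i$ are pairwise non-birational, so no two of the pullbacks are stably birational. Lemma~\ref{lem:neg}(1) and (2) complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orbits}]
Pseudo-automorphisms act linearly on $N^1(\Mbar{0}{n})$, and they permute the prime divisors while preserving their birational types. By the preceding proof, the negative prime divisors form infinitely many orbits.

Suppose that the translates of pseudo-effective classes $\xi_1,\dots,\xi_k$ span a dense subcone. Let $D$ and $\alpha$ satisfy~\eqref{eq:neg}. Then $\alpha\cdot g\xi_i<0$ for some $i$ and some pseudo-automorphism $g$. So $g^{-1}D$ is one of the finitely many divisors attached to $\xi_i$ by Lemma~\ref{lem:neg}(3). This leaves only finitely many orbits, a contradiction.

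For the second statement, let $D$ be negative. Some monomial in the given generators is a non-zero section of $\OO(D)$. Since $D$ is rigid, this section has divisor $D$. Since $D$ is prime, one of the generators has divisor $D$.
\end{proof}

\subsection{Fewer points}

\begin{proof}[Proof of Proposition~\ref{prop:seven}]
Let $B_k$ be the sum of the boundary divisors that separate $k$ points from the other $n-k$. The canonical class $K$ of $\Mbar{0}{n}$ satisfies the standard formula
\[
-K\sim_\QQ\Xi:=\sum_{2\leq k\leq n/2}\Big(2-\frac{k(n-k)}{n-1}\Big)B_k .
\]
For $5\leq n\leq7$ the coefficients of $\Xi$ lie in $[0,1)$, so $(\Mbar{0}{n},\Xi)$ is klt.

Let $D$ and $\alpha$ satisfy~\eqref{eq:neg}, and choose an effective ample $\QQ$-divisor $A$ with $\alpha\cdot(D+A)<0$. Then $D+A$ is big, and $D$ is a component of its stable base locus. For small rational $t>0$ the pair $(\Mbar{0}{n},\Xi+t(D+A))$ is klt, and its log canonical class is $t(D+A)$. For a projective klt pair with big log canonical class, every component of the stable base locus of that class is uniruled~\cite[Theorem A]{BBP}. Hence $D$ is uniruled.
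\end{proof}

\end{document}
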